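# Collapsed limits of Einstein manifolds need not be manifolds almost everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge7$ we exhibit a sequence of closed $n$-dimensional Einstein manifolds with $\operatorname{Ric}=(n-1)g$ whose measured Gromov–Hausdorff limit fails to be locally contractible on a set of positive measure. In particular, no open subset of full measure is a topological manifold. This answers a question of A. Naber in the negative within the class of Einstein manifolds. The proof inserts Schwarzschild bubbles one at a time, at a sequence of points accumulating on a set of positive measure. It adapts an inductive scheme used by L. Marini and G. Veronelli for convex hypersurfaces. As a consequence, the regular set of a collapsed Einstein limit need not be open.

## 1. Introduction

Let $(M_j,g_j)$ be closed $n$-dimensional Riemannian manifolds, with a uniform upper bound on the diameter and a uniform lower bound on the Ricci curvature. Endow them with their normalized volume measures. A subsequence converges in the measured Gromov–Hausdorff sense to a compact metric measure space $(X,d,\nu)$. The sequence is *non-collapsed* if the volumes are bounded away from zero, and *collapsed* if they tend to zero. The basic structure of $X$ is described by the following result.

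**Theorem 1.1** ([1, 8, 9, 11]). *There is an integer $k\le n$ such that the set $\mathcal R$ of points all of whose tangent cones are $\mathbb R^k$ has full $\nu$-measure. If the $M_j$ are Einstein and non-collapsed, then $\mathcal R$ is open, it is a smooth Einstein $n$-manifold, and its complement has Hausdorff codimension at least four.*

Much less is known for collapsed Einstein manifolds. In dimension four, under an $L^2$ bound on the curvature, J. Cheeger and G. Tian proved that the curvature stays locally bounded away from finitely many points [10]. Away from those points the limit is an orbifold [18]. For two-dimensional limits see [7], and for recent examples of Einstein four-manifolds collapsing to a disk see [20].

A. Naber asked whether every collapsed limit contains an open subset of full measure which is a topological manifold [17, Open Problem 3.4]. Under a lower Ricci bound alone, counterexamples were found by E. Hupp, A. Naber and K.-H. Wang [14] and by S. Zhou [22, 23]. Their limits have no manifold points at all. These constructions cut and paste metrics, using the room left by a curvature inequality. Einstein metrics are real analytic and admit no local modifications, so the following case is not covered by them.

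**Question 1.2.** Suppose that the $M_j$ are Einstein. Does $X$ contain an open subset of full measure which is a smooth, or at least a topological, manifold?

Our main result gives a negative answer.

**Theorem A.** *For every $n\ge7$ there exist closed $n$-manifolds $(M_j,g_j)$ with $\operatorname{Ric}_{g_j}=(n-1)g_j$, converging in the measured Gromov–Hausdorff sense to a space $(X,d,\nu)$, and a compact set $K\subset X$ with $\nu(K)>0$, with the following property. For every open set $\Omega$ meeting $K$, the image of $H_2(\Omega;\mathbb Z)\to H_2(X;\mathbb Z)$ has infinite rank.*

*In particular, no point of $K$ has a contractible neighborhood, and $K$ is disjoint from every open subset of $X$ which is a topological manifold, with or without boundary.*

For $n=7,8$, the space $X$ is homeomorphic to a three-dimensional polytope with infinitely many open balls removed. This is the topological picture of [22].

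The scheme of the proof comes from Marini and Veronelli [16], who build on [19] and [12]. They insert a singularity in a convex graph at each point of a dense sequence, and take each new perturbation so small that the earlier ones survive. Their induction continues because strict convexity allows one more perturbation and is inherited by the result. The constructions in [14, 22] have a similar structure. Our task is to find a condition that plays this role for the Einstein equation.

The condition is non-degeneracy of the linearized equation on tensors invariant under a torus and an involution. Given such a manifold, we divide it by a large cyclic subgroup of the torus. We then fill in the resulting short circle, near one orbit, with a small Riemannian Schwarzschild metric. This opens a hole in the orbit space. The gluing is obstructed, and we identify the leading term of the obstruction with the gradient of an explicit function on the orbit space. At a non-degenerate critical point we obtain a new Einstein metric, and we prove that it is again non-degenerate. The function depends on the direction of the circle. By varying this direction, we can place the holes so that they accumulate on a set of positive measure.

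Several ingredients have earlier sources. Schwarzschild surgery with small Ricci curvature is due to M. Anderson [2]. Fillings of tori which produce exact Einstein metrics appear in [3, 4]. We treat the obstruction in the manner of O. Biquard [6], and our balancing condition is a Riemannian analogue of the geodesic motion of small black holes [13].

Unlike the examples in [14, 22, 23], our limits do contain a dense open manifold. We do not know whether this can fail for Einstein limits, nor whether Theorem A holds for $4\le n\le6$.

The construction also shows that the openness statement in Theorem 1.1 does not survive collapse.

**Corollary B.** *For every $n\ge7$ there is a limit of closed Einstein $n$-manifolds in which the closure of $X\setminus\mathcal R$ has positive measure. In particular, $\mathcal R$ is not open.*

If the dimension is allowed to grow, the manifold part can be made as small as we wish.

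**Corollary C.** *For every $\eta>0$ there are $n$ and a limit of closed Einstein $n$-manifolds in which every open subset that is a topological manifold has measure less than $\eta$.*

In Section 2 we study the linearized Einstein equation on the Schwarzschild model. Section 3 contains the gluing construction which adds one hole. In Section 4 we iterate it and prove Theorem A and its corollaries.

## 2. The Schwarzschild model and its deformations

We use the conventions of [5]. Thus $\delta=-\operatorname{div}$, $\delta^*$ is the symmetrized covariant derivative, $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian, and $Bh=\delta h+\frac12d\operatorname{tr}h$. For any metric,
$$
\operatorname{Ric}'(h)=\tfrac12\Delta_Lh-\delta^*Bh,\qquad B(\operatorname{Ric})=0,\qquad 2B\delta^*=Q:=\nabla^*\nabla-\operatorname{Ric}. \tag{2.1}
$$
If $\operatorname{Ric}=Eg$, it follows that
$$
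B(\Delta_L-2E)=QB. \tag{2.2}
$$

The Riemannian Schwarzschild metric is the complete Ricci-flat metric on $S=\mathbb R^2\times\mathbb S^2$ given by
$$
g_S=N^2d\theta^2+N^{-2}dr^2+r^2g_{\mathbb S^2},\qquad N^2=1-\frac1r,\quad r\ge1,\quad\theta\in\mathbb R/4\pi\mathbb Z .
$$
On $\{r>1\}$ we use coordinates $(\xi,\theta)$, with $\xi\in\mathbb R^3$ and $|\xi|=r$. For $l\ge2$, our model is $S\times\mathbb R^{l-1}$ with the metric $\hat g=g_S+dy^2$. A tensor on it is *invariant* if it is preserved by the translations in $(\theta,y)$ and by $(\theta,y)\mapsto(-\theta,-y)$.

A bound $O(r^a)$ includes the corresponding bounds $O(r^{a-j})$ on $j$-th derivatives. For instance, if $g_F=d\xi^2+d\theta^2+dy^2$, then $m:=\hat g-g_F=O(r^{-1})$ on $\{r\ge2\}$. Integrals over $S$ are taken on $S\times\{0\}$.

The functions $u_i=(1-\frac1{2r})\xi_i$, $i=1,2,3$, are smooth and harmonic on $S$. Hence the tensors $o_i=\operatorname{Hess}u_i$ satisfy
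$$
\operatorname{tr}o_i=0,\qquad\delta o_i=0,\qquad\Delta_Lo_i=0,\qquad o_i=O(r^{-2}).
$$
They are non-zero, so by symmetry $\int_S\langle o_i,o_j\rangle=\kappa\delta_{ij}$ with $0<\kappa<\infty$.

From now on we fix $\beta=1/4$. The next lemma is a linearized form of Israel's uniqueness theorem, and its proof linearizes the identities of [15, 21].

**Lemma 2.1.** *Let $h$ be an invariant symmetric $2$-tensor on $S\times\mathbb R^{l-1}$ with $\Delta_Lh=0$ and $|h|\le Cr^{-\beta}$. Then $h$ is a linear combination of $o_1,o_2,o_3$.*

*Proof.* Interior estimates give $h=O(r^{-\beta})$. The components of $h$ involving $dy$ are decaying functions and $1$-forms on $S$ in the kernel of $\nabla^*\nabla$. They vanish by the maximum principle. By (2.2), the same argument gives $Bh=0$. Thus $h$ is a tensor on $S$ with $\operatorname{Ric}'(h)=0$.

On $\{r>1\}$ write $g_S+sh=N^2d\theta^2+\gamma$, where now $N$ and $\gamma$ depend on $s$. A dot denotes the derivative at $s=0$. Up to $O(s^2)$, the static equations hold:
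$$
\Delta_\gamma N=0,\qquad N\operatorname{Ric}_\gamma=\operatorname{Hess}_\gamma N,\qquad\operatorname{Scal}_\gamma=0 .
$$
Let $w=|\nabla N|$ and $\mathbf n=\nabla N/w$. Let $H$ and $\mathrm{II}^\circ$ be the mean curvature and the trace-free second fundamental form of the level sets of $N$. Up to $O(s^2)$, we have $wH=-\partial_{\mathbf n}w$, and Bochner's formula reads
$$
\tfrac12\Delta_\gamma w^2=\tfrac32|\nabla w|^2+\tfrac12|\nabla^Tw|^2+w^2|\mathrm{II}^\circ|^2+\frac wN\langle\nabla w,\nabla N\rangle .
$$
The tangential gradient $\nabla^Tw$ and $\mathrm{II}^\circ$ are $O(s)$. Hence $\operatorname{div}_\gamma(N^{-1}\nabla\sqrt w)=O(s^2)$. Also $\operatorname{div}_\gamma(N^{-1}\nabla N^2)=O(s^2)$. At $s=0$ we have $w=1/(2r^2)$, so the function
$$
Z=\sqrt{2w}-1+N^2
$$
vanishes identically. Therefore $\operatorname{div}_\gamma(N^{-1}\nabla\dot Z)=0$.

With $e_\theta=N^{-1}\partial_\theta$, we have
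$$
\dot N=\tfrac12Nh(e_\theta,e_\theta),\qquad\dot w=\partial_{\mathbf n}\dot N-\tfrac12w\,h(\mathbf n,\mathbf n),\qquad\dot Z=r\dot w+2N\dot N .
$$
Thus $\dot Z\to0$ as $r\to\infty$. Since $h$ is smooth and rotation invariant, $h(e_\theta,e_\theta)-h(\mathbf n,\mathbf n)\to0$ as $r\to1$, so $\dot Z\to0$ there as well. The maximum principle gives $\dot Z=0$.

Consider vector fields $Y=a\mathbf n+Y^T$ independent of $\theta$, where $Y^T$ is an $r$-dependent vector field on $\mathbb S^2$. For $V$ tangent to $\mathbb S^2$,
$$
\mathcal L_Yg_S(\mathbf n,\mathbf n)=2\partial_{\mathbf n}a,\qquad\mathcal L_Yg_S(\mathbf n,V)=V(a)+r^2g_{\mathbb S^2}(\partial_{\mathbf n}Y^T,V). \tag{2.3}
$$
Take $a=\dot N/w$, and integrate in $r$ to find $Y^T$ such that $h_1=h-\mathcal L_Yg_S$ has no $(\mathbf n,V)$ components. The variation $h_1$ solves the linearized equations, with $\dot N=0$ and $\dot Z=0$. Hence $\dot w=0$ and $h_1(\mathbf n,\mathbf n)=0$. So $h_1=r^2\tau(r)$, with $\tau(r)$ a symmetric tensor on $\mathbb S^2$.

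For this variation, $wH=-\partial_{\mathbf n}w$ gives $\dot H=0$. Up to $O(s^2)$, the Codazzi and Gauss equations of the level sets are
$$
\operatorname{div}\mathrm{II}^\circ=\tfrac12d^TH+N^{-1}d^Tw,\qquad\operatorname{Scal}=-2N^{-1}\partial_{\mathbf n}w+\tfrac12H^2-|\mathrm{II}^\circ|^2 .
$$
There are no non-zero trace-free divergence-free symmetric tensors on $\mathbb S^2$, so the variation of $\mathrm{II}^\circ$ vanishes. Hence the variation $\frac12\partial_{\mathbf n}\tau$ of the shape operator vanishes, and $\tau$ is independent of $r$. By the Gauss equation, $\tau$ preserves the curvature of $\mathbb S^2$ to first order. Modulo a Lie derivative, $\tau=fg_{\mathbb S^2}$, and then $\Delta f+2f=0$, so that $fg_{\mathbb S^2}=-\operatorname{Hess}f$. Thus $\tau$ is a Lie derivative of $g_{\mathbb S^2}$. After changing $Y^T$, we have $h=\mathcal L_Yg_S$ on $\{r>1\}$.

Integrating (2.3) shows that $Y$ is bounded near $r=1$, that $a=O(r^{1-\beta})$, and that $Y^T$ converges in $C^1(\mathbb S^2)$ at the rate $r^{-\beta}$. Since $h$ decays, the limit is a Killing field of $\mathbb S^2$. We subtract it and obtain $|Y|\le Cr^{1-\beta}$.

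From $Bh=0$ we get $\nabla^*\nabla Y=0$. The Cartesian components of $Y$ therefore satisfy $\Delta_{\mathbb R^3}Y_i=O(r^{-2-\beta})$. Since they grow sublinearly, they have limits at infinity. Choose $u\in\operatorname{span}\{u_i\}$ with $|Y-\nabla u|\to0$ at infinity. On $\{r>1\}\subset S$, the function $|Y-\nabla u|$ is bounded and subharmonic, while $\log N$ is harmonic and tends to $-\infty$ as $r\to1$. The maximum principle gives $|Y-\nabla u|+\eta\log N\le0$ for every $\eta>0$. Hence $Y=\nabla u$ and $h=2\operatorname{Hess}u$. ∎

Next we compute how the tensors $o_i$ pair with a perturbation of linear growth. Fix a cutoff function $\zeta(r)$, equal to $0$ for $r\le2$ and to $1$ for $r\ge3$.

**Lemma 2.2.** *Let*
$$
L=\sum_{j=1}^3\xi_j\big(\alpha_j(d\xi^2+d\theta^2)+d\theta\cdot C_j+P_j\big), \tag{2.4}
$$
*where $\alpha_j\in\mathbb R$, and $C_j$ and $P_j$ are constant linear and quadratic forms in $dy$. Then $\operatorname{Ric}'_{\hat g}(\zeta L)=O(r^{-2})$ and*
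$$
\int_S\langle\operatorname{Ric}'_{\hat g}(\zeta L),o_i\rangle=-\kappa\big(\alpha_i+\tfrac12\operatorname{tr}P_i\big).
$$

*Proof.* The decay follows from $\operatorname{Ric}'_{g_F}(L)=0$ and $m=O(r^{-1})$. The terms containing $C_j$ are odd under $y\mapsto-y$, so they do not contribute to the integral.

If $D=O(1)$ is invariant, then $\int_S\langle\operatorname{Ric}'(D),o_i\rangle=0$. Indeed, we use (2.1) and integrate by parts on $\{r\le R\}$. The interior terms vanish, and the boundary terms are $O(R^{-1})$.

We may therefore replace $\zeta L$ with $\sum_ju_j(\alpha_jg_S+P_j)$. Let $u$ be harmonic. The conformal change formula in dimension four gives $\operatorname{Ric}'(ug_S)=-\operatorname{Hess}u$, and (2.1) gives $\operatorname{Ric}'(uP_j)=-\frac12(\operatorname{tr}P_j)\operatorname{Hess}u$. The formula follows. ∎

## 3. Adding a hole to an Einstein manifold

Let $n=l+3$ and $E=n-1$. For a metric $g$ put $A_g=\frac12\Delta_L-E$.

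**Definition 3.1.** A closed connected $n$-manifold $(M,g)$ with $\operatorname{Ric}=Eg$ is *admissible* if it carries an isometric action of $T\rtimes\mathbb Z_2$, where $T=\mathbb R^l/\Lambda$ is a torus on which $\mathbb Z_2$ acts by inversion, and:

1. $T$ has no fixed points;
2. a dense open subset of $M$ is equivariantly identified with $U\times T$, where $U$ is a $3$-manifold, $T$ acts by translations, and $\mathbb Z_2$ acts by $(x,a)\mapsto(x,-a)$;
3. $A_g$ and $Q_g$ are injective on invariant symmetric $2$-tensors and invariant $1$-forms, respectively.

On $U\times T$, invariance forces $g=\gamma+G$, where $\gamma$ is a metric on $U$ and $G(x)$ is a scalar product on $\mathbb R^l$. We write $(X,d,\nu)$ for the orbit space $M/T\supset U$, with the quotient distance and the push-forward of the normalized volume. For $e\in\mathbb R^l\setminus\{0\}$ define on $U$
$$
W_e=\log\big(G(e,e)\det G\big).
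$$
Its differential depends only on the direction of $e$.

**Proposition 3.2.** *Let $(M,g)$ be admissible. Let $e\in\Lambda$ be a primitive vector whose Killing field has no zeros, and let $x_0\in U$ be a non-degenerate critical point of $W_e$. For every large prime $p$ there is an admissible manifold $(M',g')$ with lattice $\Lambda'=\Lambda+\mathbb Z\,e/p$, with $X'=X\setminus D$ and $U'=U\setminus\overline D$, where $D$ is an open coordinate ball. As $p\to\infty$:*

- *(a) $D$ shrinks to $x_0$, and $G'\to G$ in $C^2_{\rm loc}(U\setminus\{x_0\})$;*
- *(b) $(1-o(1))\,d\le d'\le d+o(1)$ uniformly on $X'$, and lengths of curves outside any fixed neighborhood of $x_0$ change by a factor $1+o(1)$;*
- *(c) $\nu'\to\nu$ in total variation;*
- *(d) for all $a\in\mathbb R^l$, the corresponding Killing fields satisfy $\sup|a|_{g'}\le2\sup|a|_g$.*

*Proof.* Put $\varepsilon=1/(4\pi p)$. The center of the hole is a parameter $t$, ranging in a small closed ball $\mathcal P$ around $x_0$. All constants are independent of $\varepsilon$ and $t$.

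**Step 1: the manifold and the approximate metrics.** Write $\Lambda=\mathbb Ze\oplus\Lambda_0$. The circle $\mathbb Re/\mathbb Ze$ acts on $M$ with finitely many isotropy groups, all of them finite. Hence $\mathbb Z_p=\Lambda'/\Lambda$ acts freely for large primes $p$.

Let $\Phi_t(z)$, $|z|\le3z_0$, be normal coordinates centered at $t$ for the metric $\gamma/G(e,e)$, depending smoothly on $t$. Here $z_0>0$ is small and fixed. If $\mathcal P$ is small, there are compactly supported diffeomorphisms $\varphi_t$ of $U$, smooth in $t$, with $\varphi_t\circ\Phi_{x_0}=\Phi_t$ on $\{|z|\le2z_0\}$. The Einstein metrics $g_t=(\varphi_t\times\mathrm{id})^*g$ descend to $M/\mathbb Z_p$.

Over $\Phi_{x_0}(\{|z|\le2z_0\})$ put $z=\varepsilon\xi$, and write the fiber variable as $\varepsilon(\theta e+y)$, with $y\in\operatorname{span}\Lambda_0\cong\mathbb R^{l-1}$. On $M/\mathbb Z_p$ the variable $\theta$ has period $4\pi$. We can therefore replace this region with
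$$
\{r\le2z_0/\varepsilon\}\subset S\times\big(\mathbb R^{l-1}/\varepsilon^{-1}\Lambda_0\big).
$$
The result is a closed manifold $M'$ satisfying conditions 1 and 2 for the lattice $\Lambda'$.

At $z=0$ the metric $g_t$ has the form $\varepsilon^2a_t\big(d\xi^2+(d\theta+c_t\cdot dy)^2+|b_t\,dy|^2\big)$. The number $a_t>0$, the vector $c_t$ and the invertible matrix $b_t$ are smooth in $t$ and independent of $\varepsilon$. We call $(\xi,\theta+c_t\cdot y,b_ty)$ the *adapted coordinates*. This change of coordinates is a diffeomorphism of $S\times\mathbb R^{l-1}$. It fixes $S\times\{0\}$ pointwise and preserves the class of invariant tensors, all of which descend to the quotient.

In adapted coordinates,
$$
g_t=\varepsilon^2a_t(g_F+k),\qquad k=k_t(\varepsilon\xi)=\varepsilon L_t+O(\varepsilon^2r^2),
$$
where the coefficients of $k_t(z)$ are smooth in $(t,z)$ and vanish at $z=0$. By the choice of $\Phi_t$, the tensor $L_t$ has the form (2.4), with $\alpha_i=\partial_{z_i}\log G(e,e)$ and $\alpha_i+\operatorname{tr}P_i=\partial_{z_i}\log\det G$. Thus
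$$
2\alpha_i+\operatorname{tr}P_i=f_i(t):=\partial_{z_i}(W_e\circ\Phi_t)(0). \tag{3.1}
$$
By assumption, $f(x_0)=0$ and $Df(x_0)$ is invertible.

Let $\chi$ be a cutoff function equal to $1$ on $[0,z_0]$ and supported in $[0,2z_0)$. Define $g_{\varepsilon,t}=g_t$ outside the glued region. Inside it, in adapted coordinates, set
$$
g_{\varepsilon,t}=\varepsilon^2a_t\big(\hat g+\zeta k-(1-\chi(\varepsilon r))\,m\big). \tag{3.2}
$$

Let $\rho=\varepsilon r$ in the glued region and $\rho=2z_0$ elsewhere. Then $|\nabla^j\mathrm{Rm}|\le C_j\rho^{-2-j}$. For an invariant tensor $h$, let $\|h\|_{j,b}$ be the supremum over $q\in M'$ of $\rho(q)^b$ times the scale-invariant $C^{j,1/2}$ norm of $\exp_q^*h$ on the ball of radius $c\rho(q)$ in $T_qM'$. Here $c$ is small and fixed, and we use the metric $g_{\varepsilon,x_0}$. Since we work in the tangent spaces, Schauder estimates hold uniformly, regardless of the injectivity radius.

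The passage to adapted coordinates acts on invariant tensors by the substitutions $d\theta\mapsto d\theta+c_t\cdot dy$ and $dy\mapsto b_t\,dy$. This action and its $t$-derivatives are uniformly bounded in these norms. Likewise, all $t$-derivatives of $g_{\varepsilon,t}$ are bounded in each norm $\|\cdot\|_{j,0}$.

**Step 2: the error.** For invariant $h$ put
$$
F(t,h)=\operatorname{Ric}(g_{\varepsilon,t}+h)-E(g_{\varepsilon,t}+h)+\delta^*_{g_{\varepsilon,t}+h}B_{g_{\varepsilon,t}}h .
$$
Its linearization at $h=0$ is $A_t:=A_{g_{\varepsilon,t}}$. Since $g_t$ is Einstein, on $\{3\le r\le z_0/\varepsilon\}$ we have
$$
F(t,0)=\operatorname{Ric}(g_F+m+k)-\operatorname{Ric}(g_F+k)-E\varepsilon^2a_tm .
$$
The difference of Ricci tensors vanishes for $k=0$. Its first two derivatives with respect to $k$, in scale-invariant norms, have size $r^{-3}$: a factor $r^{-2}$ comes from differentiation and a factor $r^{-1}$ from $m$. Taylor's formula gives, with norms taken with respect to $\hat g$,
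$$
F(t,0)=\varepsilon\operatorname{Ric}'_{\hat g}(\zeta L_t)+O(\varepsilon^2r^{-1})=O(\varepsilon r^{-2}). \tag{3.3}
$$
The same expansion holds on $\{r\le3\}$, directly from (3.2). Where $z_0\le\rho\le2z_0$, the metrics $g_{\varepsilon,t}$ and $g_t$ differ by $O(\varepsilon)$ with respect to $g_t$. Outside the glued region $F(t,0)=0$. The bounds persist after differentiating in $t$, because $\partial_t^jk=O(\varepsilon r)$. Hence
$$
\|\partial_t^jF(t,0)\|_{0,\beta+2}\le C\varepsilon,\qquad j=0,1,2. \tag{3.4}
$$

**Step 3: the linear estimates.** Choose a smooth compactly supported function $\vartheta(r)\ge0$ with $\int_S\vartheta\langle o_i,o_j\rangle=\delta_{ij}$. Put $O_i=\vartheta o_i$ in adapted coordinates, so that $\|O_i\|_{0,\beta+2}\le C\varepsilon^\beta$. Let $\mathcal E$ be the space of invariant $C^{2,1/2}$ symmetric tensors $h$ with $\int_S\langle h,O_i\rangle_{\hat g}=0$ for $i=1,2,3$. These conditions involve only the pull-back of $h$ to $S\times\{0\}$, so $\mathcal E$ does not depend on $t$.

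We claim that, for small $\varepsilon$,
$$
\|h\|_{2,\beta}+\varepsilon^\beta|\lambda|\le C\|A_th-\lambda\cdot O\|_{0,\beta+2},\qquad h\in\mathcal E,\ \lambda\in\mathbb R^3, \tag{3.5}
$$
and that, for invariant $1$-forms $\omega$,
$$
\|\omega\|_{2,\beta}\le C\|Q_{g_{\varepsilon,t}}\omega\|_{0,\beta+2}. \tag{3.6}
$$

Suppose (3.5) fails. Then along a sequence with $\varepsilon\to0$ and $t$ convergent, its left side equals $1$ and the norm on its right side tends to $0$. On a subsequence, $\varepsilon^\beta\lambda\to\hat\lambda$, and $\varepsilon^{\beta-2}a_t^{-1}h$ converges locally in $C^2$ to an invariant tensor $\hat h$ on the model with
$$
\tfrac12\Delta_L\hat h=\hat\lambda\cdot O,\qquad\hat h=O(r^{-\beta}).
$$
Pairing with $o_i$ and integrating by parts gives $\hat\lambda=0$. Lemma 2.1 and the definition of $\mathcal E$ then give $\hat h=0$.

Since $\varepsilon^\beta\lambda\to0$, the Schauder estimates provide points $q$ at which $\rho^\beta|h|$ is bounded away from zero. Since $\hat h=0$, we have $\rho(q)/\varepsilon\to\infty$. Up to a subsequence, two cases remain.

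- If $\rho(q)\to0$, we rescale by $\rho(q)$. The components of $h$ converge to harmonic functions on $\mathbb R^3\setminus\{0\}$ which are bounded by $C|z|^{-\beta}$ and are not all zero. This is impossible, because $0<\beta<1$.
- If $\rho(q)$ is bounded below, we lift to $M$. In the limit we find a non-zero invariant solution of $A_{g_t}h=0$ on the complement of one orbit, with $|h|+\rho|\nabla h|\le C\rho^{-\beta}$. The orbit has codimension three and $\beta<1$, so $h$ is a distributional solution on $M$. It is therefore smooth, which contradicts condition 3.

This proves (3.5). The proof of (3.6) is the same, except that the limit on the model vanishes by the maximum principle.

The operator $A_t$ is elliptic and self-adjoint, so it has index zero on invariant tensors. The map $(h,\lambda)\mapsto A_th-\lambda\cdot O$ on $\mathcal E\times\mathbb R^3$ then also has index zero. By (3.5), it is an isomorphism onto the invariant $C^{0,1/2}$ tensors.

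**Step 4: solving modulo the obstruction.** Write $F(t,h)=F(t,0)+A_th+R(t,h)$. In scale-invariant charts, $R$ is a smooth function of $t$ and of the $2$-jet of $h$, and it vanishes to second order at $h=0$. Moreover $\|h\|_{2,0}\le\varepsilon^{-\beta}\|h\|_{2,\beta}$. Consequently, on bounded sets, the map $(t,\tilde h)\mapsto\varepsilon^{-1}R(t,\varepsilon\tilde h)$ and its derivatives of order at most two are $O(\varepsilon^{1-\beta})$, from the norm $\|\cdot\|_{2,\beta}$ to the norm $\|\cdot\|_{0,\beta+2}$.

By (3.4) and (3.5), the contraction principle applies to the unknowns $\tilde h=h/\varepsilon$ and $\tilde\lambda=\varepsilon^{\beta-1}\lambda$. We obtain $h_t\in\mathcal E$ and $\lambda(t)\in\mathbb R^3$, smooth in $t$, with
$$
F(t,h_t)=\lambda(t)\cdot O . \tag{3.7}
$$
Implicit differentiation bounds $(\tilde h,\tilde\lambda)$ uniformly in $C^2(\mathcal P)$. In particular,
$$
\|h_t\|_{2,\beta}\le C\varepsilon,\qquad\|\lambda/\varepsilon\|_{C^2(\mathcal P)}\le C\varepsilon^{-\beta}. \tag{3.8}
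$$

**Step 5: the obstruction.** Put $\hat h=\varepsilon^{-2}a_t^{-1}h_t$. Then $\hat h=O(\varepsilon^{1-\beta}r^{-\beta})$, with two derivatives. On $\{r\le z_0/\varepsilon\}$,
$$
A_th_t=\tfrac12\Delta_{L,\hat g}\hat h+O(\varepsilon^{2-\beta}r^{-1-\beta}),\qquad R(t,h_t)=O(\varepsilon^{2-2\beta}r^{-2-2\beta}).
$$
We pair (3.7) with $\chi(2\varepsilon r)o_i$ and integrate over $S$. The right side gives $\lambda_i(t)$. On the left side:

- the two error terms above contribute $O(\varepsilon^{2-2\beta})$;
- the term $\frac12\Delta_{L,\hat g}\hat h$ contributes $O(\varepsilon^2)$, since $\Delta_L(\chi(2\varepsilon r)o_i)$ is $O(\varepsilon^4)$ and is supported in a region of volume $O(\varepsilon^{-3})$ where $\hat h=O(\varepsilon)$;
- by (3.3), (3.1) and Lemma 2.2, the term $F(t,0)$ contributes $-\frac\kappa2\varepsilon f_i(t)+O(\varepsilon^2|\log\varepsilon|)$.

Since $\beta=1/4$, the function $\lambda/\varepsilon+\frac\kappa2f$ is $O(\varepsilon^{1/2})$ in $C^0(\mathcal P)$. By (3.8) it is $O(\varepsilon^{-1/4})$ in $C^2(\mathcal P)$. Interpolation gives
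$$
\big\|\lambda/\varepsilon+\tfrac\kappa2f\big\|_{C^1(\mathcal P)}\le C\varepsilon^{1/8}.
$$
Hence there are points $t_\varepsilon\to x_0$ at which $\lambda(t_\varepsilon)=0$ and $D\lambda(t_\varepsilon)$ is invertible. From now on $t=t_\varepsilon$ and $g'=g_{\varepsilon,t}+h_t$.

**Step 6: admissibility.** By elliptic regularity $g'$ is smooth. It satisfies $\operatorname{Ric}_{g'}-Eg'+\delta_{g'}^*\omega=0$, where $\omega=B_{g_{\varepsilon,t}}h_t$. Applying $B_{g'}$ gives $Q_{g'}\omega=0$. The operators $Q_{g'}$ and $A_{g'}$ differ from those of $g_{\varepsilon,t}$ by $O(\varepsilon^{1-\beta})$ in operator norm, so the conclusions of Step 3 hold for them too. Thus $Q_{g'}$ is injective on invariant forms, $\omega=0$, and $g'$ is Einstein.

It remains to show that $A_{g'}$ is injective. Let $\psi$ be invariant, with $A_{g'}\psi=0$. By (2.2), $B\psi=0$. The Hodge Laplacian acts on $\operatorname{tr}\psi$ as multiplication by $2E$, so $Q(d\operatorname{tr}\psi)=0$. Hence $\operatorname{tr}\psi$ is constant, and therefore zero. It follows that $\delta\psi=0$.

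Now differentiate (3.7) at $t_\varepsilon$ in an arbitrary direction. Let $\dot g$, $\dot\omega$ and $\dot\lambda$ be the derivatives of $g_{\varepsilon,t}+h_t$, $B_{g_{\varepsilon,t}}h_t$ and $\lambda$. Since $\omega$ and $\lambda$ vanish at $t_\varepsilon$,
$$
A_{g'}\dot g+\delta^*_{g'}(\dot\omega-B_{g'}\dot g)=\dot\lambda\cdot O .
$$
The left side is $L^2(g')$-orthogonal to $\psi$. As $D\lambda(t_\varepsilon)$ is invertible, $\psi$ is orthogonal to each $O_i$. It is also orthogonal to the range of $A_{g'}$. By Step 3 these together span all invariant $C^{0,1/2}$ tensors, so $\psi=0$.

**Step 7: comparison of the geometries.** We use $\varphi_t$ to identify $X'$ with $X\setminus D$, where $D=\Phi_t(\{|z|<\varepsilon\})$. Then (a) follows from (3.2) and (3.8).

Outside $\{r\le\varepsilon^{-1/2}\}$ we have $g'=(1+o(1))g$ uniformly. Inside this region,
$$
g'=(1+o(1))\,\varepsilon^2a_t\,\hat g,\qquad g=(1+o(1))\,\varepsilon^2a_t\,g_F .
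$$
The metrics $\hat g$ and $g_F$ have the same volume form, which gives (c). The fiber part of $\hat g$ is at most that of $g_F$, which gives (d). The base part of $\hat g$ is at least that of $g_F$, which gives the lower bound in (b). Finally, the image of this region in $X'$ has diameter $O(\varepsilon^{1/2})$. Modifying a minimizing curve of $X$ between its first and last points in $\{|\xi|\le\varepsilon^{-1/2}\}$ gives the upper bound in (b). ∎

## 4. Proofs of the results

To iterate Proposition 3.2 we need an initial manifold on which every point of some ball is a non-degenerate critical point of some $W_e$. This property must also survive small perturbations.

For $n=7$ let $M_0=\mathbb S^7\subset\mathbb C^4$. For $n=8$ let $M_0=\mathbb S^3\times\mathbb S^5\subset\mathbb C^5$, with radii chosen so that $\operatorname{Ric}=Eg$. The torus $\mathbb R^l/2\pi\mathbb Z^l$ rotates the coordinates, and $\mathbb Z_2$ acts by complex conjugation. The squared moduli $\mu_1,\dots,\mu_l$ of the coordinates identify the orbit space $X_0$ with a convex polytope in a three-dimensional affine space. On its interior $U_0$ we have $G_0=\operatorname{diag}(\mu_1,\dots,\mu_l)$.

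**Lemma 4.1.** *The manifold $M_0$ is admissible. Moreover, there are a closed ball $K_0\subset U_0$ and $\eta_0>0$ with the following property. If $x\in K_0$ and the $2$-jet of $G$ at $x$ is within $\eta_0$ of that of $G_0$, then $x$ is a non-degenerate critical point of $\log(G(e,e)\det G)$ for some $e\ne0$.*

*Proof.* Conditions 1 and 2 are clear. We measure eigenvalues in units of the Einstein constant. On a round sphere of dimension $q\ge3$:

- the non-zero eigenvalues on functions, and those on exact $1$-forms, are $j(j+q-1)/(q-1)$ with $j\ge1$, so they exceed $1$ and differ from $2$;
- the eigenvalues of the Hodge Laplacian on coexact $1$-forms are at least $2$, with equality exactly for Killing forms;
- on trace-free symmetric tensors, $\Delta_L\ge2q/(q-1)>2$.

On a product, eigenvalues add, and a sum of two non-zero ones exceeds $2$. Hence $A$ is injective on $M_0$, and the kernel of $Q$ consists of Killing forms. A Killing field commuting with the maximal torus $T$ belongs to its Lie algebra, so conjugation reverses it. This proves condition 3.

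The function $\sum\mu_a$ is constant on $X_0$. So for $e=(1,\dots,1)$ we have $W_e=\sum\log\mu_a+\text{const}$, which has a non-degenerate maximum at a point $x_*\in U_0$. The derivative of $e\mapsto dW_e(x_*)$ at this vector is
$$
\dot e\longmapsto\frac{2\sum_a\dot e_a\,d\mu_a}{\sum_a\mu_a},
$$
which is onto $T^*_{x_*}U_0$. We apply the implicit function theorem, with the $1$-jet of $G$ as a parameter. Non-degeneracy of the Hessian is an open condition on $e$ and the $2$-jet of $G$. Any small ball $K_0$ centered at $x_*$ therefore works. ∎

Put $\eta_j=2^{-j-1}$ for $j\ge1$, and fix a dense sequence $(y_i)$ in the interior of $K_0$.

**Lemma 4.2.** *There are Euclidean open balls $\mathfrak B_j$ of radius at most $\eta_j$, with pairwise disjoint closures contained in the interior of $K_0$, and admissible manifolds $(M_j,g_j)$ with orbit spaces $X_j=X_{j-1}\setminus D_j$, where $\overline{D_j}\subset\mathfrak B_j$, such that:*

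- *(i) every $y_i$ lies in some $\overline{\mathfrak B_j}$, and $\nu_0(\mathfrak B_j)\le\eta_j\nu_0(K_0)$;*
- *(ii) the $2$-jets of $G_j$ and $G_{j-1}$ differ by at most $\eta_j\eta_0$ on $K_0\setminus\bigcup_{i\le j}\mathfrak B_i$;*
- *(iii) $X_j$ is $\eta_j$-dense in $(X_{j-1},d_{j-1})$, we have $(1-\eta_j)d_{j-1}\le d_j\le d_{j-1}+\eta_j$ on $X_j$, and lengths of curves outside $\mathfrak B_j$ grow by a factor of at most $1+\eta_j$;*
- *(iv) $\|\nu_j-\nu_{j-1}\|_{TV}\le\frac12\eta_j\nu_0(K_0)$;*
- *(v) the torus orbits in $M_j$ have diameter at most $\eta_j$.*

*Proof.* Suppose that the first $j-1$ steps have been carried out. Let $x$ be the first term of $(y_i)$ outside $\bigcup_{i<j}\overline{\mathfrak B_i}$, and let $\mathfrak B_j$ be a sufficiently small ball centered at $x$. This rule ensures (i).

By (ii) and Lemma 4.1, $x$ is a non-degenerate critical point of $W_e$ on $X_{j-1}$, for some $e$. For all nearby directions $e$, the function $W_e$ still has a non-degenerate critical point in $\mathfrak B_j$. The vectors whose Killing fields vanish somewhere on $M_{j-1}$ form a finite union of proper subspaces, because there are finitely many isotropy groups and no fixed points. We can therefore choose a nearby direction which avoids these subspaces and generates a dense line in the torus.

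Given $\eta>0$, we approximate this direction by a rational one. We obtain a primitive $e\in\Lambda_{j-1}$ which satisfies the hypotheses of Proposition 3.2 at a point of $\mathfrak B_j$, and for which $\Lambda_{j-1}+\mathbb Re$ is $\eta$-dense in $\mathbb R^l$. Let $M_j$ be the manifold given by that proposition. For large $p$, properties (a)–(c) give $\overline{D_j}\subset\mathfrak B_j$ and (ii)–(iv). Also, $\Lambda_j$ is $2\eta$-dense for large $p$. By (d), the orbits then have diameter at most $C\eta$, where $C$ depends only on $M_{j-1}$. Choosing first $\eta$, then $e$, and then $p$ gives (v). ∎

*Proof of Theorem A.* First let $n\in\{7,8\}$. Define the compact sets
$$
X=\bigcap_jX_j=X_0\setminus\bigcup_jD_j,\qquad K=K_0\setminus\bigcup_j\mathfrak B_j\subset X .
$$
By (iii), the diameters of the $X_j$ are bounded, and the distances $d_j$ converge uniformly on $X\times X$ to a continuous distance $d\ge\frac12d_0$. Hence $d$ induces on $X$ its topology as a subset of the polytope $X_0$.

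Given $x_j\in X_j$, choose successively $x_{i+1}\in X_{i+1}$ with $d_i(x_i,x_{i+1})\le\eta_{i+1}$. Since $d_j\le2d_i$ for $i\ge j$, these points converge to a point of $X$ whose $d_j$-distance from $x_j$ is at most $2\eta_j$. Thus there is a Borel map $X_j\to X$ which is the identity on $X$ and whose distortion tends to zero. By (v), its composition with the projection $M_j\to X_j$ also has distortion tending to zero.

By (iv), the measures $\nu_j$ converge in total variation to a probability measure $\nu$ concentrated on $X$. Their push-forwards under the maps above also converge to $\nu$. So $M_j\to(X,d,\nu)$ in the measured Gromov–Hausdorff sense. By (i) and (iv),
$$
\nu(K)\ge\nu_0(K)-\tfrac14\nu_0(K_0)\ge\tfrac14\nu_0(K_0)>0 .
$$

Let $x\in K$. For every $J$, the point $x$ lies in the closure of the open set $\operatorname{int}K_0\setminus\bigcup_{j\le J}\overline{\mathfrak B_j}$. This set therefore contains points $y_i$ arbitrarily close to $x$, and each of them lies in some $\overline{\mathfrak B_j}$ with $j>J$. The radii tend to zero, so every neighborhood of $x$ in $X$ contains infinitely many of the spheres $\partial\mathfrak B_j$.

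Pick $q_i\in D_i$. Radial projection from $q_i$ is a continuous map $X\to\mathbb S^2$, and its restriction to $\partial\mathfrak B_j$ has degree $\delta_{ij}$. Hence the classes $[\partial\mathfrak B_j]$ are linearly independent in $H_2(X;\mathbb Z)$. This proves the theorem for $n=7,8$.

For $n\ge9$, take the product of the seven-dimensional sequence with a round sphere $\mathbb S^{n-7}$ of Einstein constant $6$, and rescale. The limit is $X\times\mathbb S^{n-7}$, and $K\times\mathbb S^{n-7}$ has the required properties. ∎

*Proof of Corollary B.* Let $n\in\{7,8\}$. No hole is added in $\mathfrak B_j$ after step $j$. So by (iii), $d$ and $d_j$ are bi-Lipschitz equivalent near each point of $\partial D_j$. By Step 7 of Proposition 3.2, $(X_j,d_j)$ is there locally bi-Lipschitz to $S/\mathbb S^1$ near its boundary. Every tangent cone of $X$ at such a point is thus homeomorphic to a closed half-space, and $\partial D_j\cap\mathcal R=\emptyset$.

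The spheres $\partial D_j$ accumulate at every point of $K$, so $K$ lies in the closure of $X\setminus\mathcal R$. Since $\nu(K)>0$ and $\nu(X\setminus\mathcal R)=0$, the set $\mathcal R$ is not open. The same argument applies to the products used for $n\ge9$. ∎

*Proof of Corollary C.* Take the $q$-fold Riemannian products of the seven-dimensional manifolds $M_j$. They are Einstein and converge to $X^q$ with the product measure. By projecting onto a factor, we see that the homological property in Theorem A holds at every point having a coordinate in $K$. Hence any open subset of $X^q$ which is a manifold lies in $(X\setminus K)^q$. This set has measure $(1-\nu(K))^q$, which is less than $\eta$ for large $q$. ∎

## References

1. M. T. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).
2. M. T. Anderson, *Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem*, Duke Math. J. 68 (1992).
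3. M. T. Anderson, *Dehn filling and Einstein metrics in higher dimensions*, J. Differential Geom. 73 (2006).
4. R. H. Bamler, *Construction of Einstein metrics by generalized Dehn filling*, J. Eur. Math. Soc. 14 (2012).
5. A. L. Besse, *Einstein Manifolds*, Springer, 1987.
6. O. Biquard, *Désingularisation de métriques d'Einstein. I*, Invent. Math. 192 (2013).
7. E. Bruè and Q. Deng, *Topology of two-dimensional collapsed spaces with lower Ricci bounds*, arXiv:2606.19189.
8. J. Cheeger and T. H. Colding, *On the structure of spaces with Ricci curvature bounded below. I*, J. Differential Geom. 46 (1997).
9. J. Cheeger and A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015).
10. J. Cheeger and G. Tian, *Curvature and injectivity radius estimates for Einstein 4-manifolds*, J. Amer. Math. Soc. 19 (2006).
11. T. H. Colding and A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).
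12. G. De Philippis and J. Núñez-Zimbrón, *The behavior of harmonic functions at singular points of RCD spaces*, Manuscripta Math. 171 (2023).
13. P. Hintz, *Gluing small black holes along timelike geodesics I: formal solution*, arXiv:2306.07409.
14. E. Hupp, A. Naber and K.-H. Wang, *Lower Ricci curvature and nonexistence of manifold structure*, arXiv:2308.03909.
15. W. Israel, *Event horizons in static vacuum space-times*, Phys. Rev. 164 (1967).
16. L. Marini and G. Veronelli, *The $L^p$-Calderón–Zygmund inequality on non-compact manifolds of positive curvature*, Ann. Global Anal. Geom. 60 (2021).
17. A. Naber, *Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds*, SIGMA 16 (2020), 104.
18. A. Naber and G. Tian, *Geometric structures of collapsing Riemannian manifolds I*, arXiv:0804.2275.
19. Y. Otsu and T. Shioya, *The Riemannian structure of Alexandrov spaces*, J. Differential Geom. 39 (1994).
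20. T. Ozuch, *Positive Einstein metrics on infinitely many four-manifolds*, arXiv:2610.08052.
21. D. C. Robinson, *A simple proof of the generalization of Israel's theorem*, Gen. Relativity Gravitation 8 (1977).
22. S. Zhou, *Examples of Ricci limit spaces with infinite holes*, arXiv:2404.00619.
23. S. Zhou, *Examples of Ricci limit spaces with infinite bubbles*, arXiv:2611.33884.
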